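\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\ee}{{\mathrm e}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\NNN}{{\mathscr N}}
\newcommand{\lll}{}
\renewcommand{\lll}{\preccurlyeq}

\begin{document}

\title{Toric modular forms and nonvanishing in cyclotomic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11F11, 11F67, 11G40}
\keywords{Toric modular forms, twisted $L$-functions, cyclotomic towers,
Hecke fields, large sieve}

\begin{abstract}
By a theorem of Borisov and Gunnells, a weight two newform is toric if
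and only if its $L$-function is nonzero at $s=1$. We show that this
almost always happens after twisting. For most newforms $f$ of large
prime level $l$, and most primes $p$ up to a small power of $l$, we
prove that $L(f,\psi,1)\neq0$ for every character $\psi$ of $p$-power
conductor whose order exceeds a power of $\log l$. In particular, the
rank of $A_f$ does not grow in the cyclotomic $\ZZ_p$-extension,
whatever its rank over $\QQ$. Moreover, a single character of
polylogarithmic conductor makes $100\%$ of the central values nonzero.
Similar statements hold at every level. The proof combines a bound for
the abelian part of a Hecke field with an estimate for simultaneous
vanishing that needs no cancellation among Gauss sums.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Let $l$ be a large integer, let $\chi$ be an even character modulo $l$,
and let $\NNN=\NNN(l,\chi)$ be the set of normalized newforms
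$f=\sum a_f(n)q^n$ of weight two, level $l$ and nebentypus $\chi$. For
a primitive Dirichlet character $\psi$, put
$L(f,\psi,s)=\sum a_f(n)\psi(n)n^{-s}$. Borisov and Gunnells \cite{BG}
identified the newforms of analytic rank zero as the toric ones. Their
theorem leaves open how often a form $f$, or a twist $f\otimes\psi$,
has this property. By work of Kato \cite{Kato}, the answer controls the
points of the abelian variety $A_f$ over abelian fields.

One expects vanishing to be confined to characters of small order. For
a fixed elliptic curve, the heuristics of \cite{DFK,MR} predict that
the vanishing twists have bounded order. A conjecture of Coates
\cite{Coates} implies that the rank grows in the cyclotomic
$\ZZ_p$-extension for only finitely many $p$.

\subsection{}
We prove versions of both predictions on average over $\NNN$, with
powers of $\log l$ in place of constants, for the primes
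$p\le l^{1/2000}$. Suppose for the moment that $l$ is prime, and let $f$
run over the newforms on $\Gamma_0(l)$ or on $\Gamma_1(l)$. Then
Theorem~\ref{main} and its corollaries say the following.
\begin{enumerate}
\item On average over $f$, at most $(\log l)^{O(1)}$ of these primes
admit a nontrivial character $\psi$ of the cyclotomic
$\ZZ_p$-extension with $L(f,\psi,1)=0$. For all the other primes,
the rank of $A_f$ in every layer equals its rank over $\QQ$.
\item For each $\varepsilon>0$ there is a $C$ such that, outside a
proportion $\varepsilon$ of the pairs $(f,p)$, we have
$L(f,\psi,1)\neq0$ for \emph{every} $\psi$ of $p$-power conductor and
order greater than $(\log l)^C$. Thus
$A_f(\QQ(\mu_{p^\infty}))\otimes\QQ$ is spanned by points of degree at
most $(\log l)^C$.
\item There is a single character $\psi$, of conductor
$(\log l)^{O(1)}$, such that $f\otimes\psi$ is toric for a proportion
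$1-o(1)$ of the forms $f$.
\end{enumerate}
The theorem itself allows any level and any nebentypus. It is a
statement about families: it does not prove the conjectures for a
fixed $f$, and it does not determine the proportion of untwisted
values $L(f,1)$ that vanish.

\subsection{}
In \S\ref{galois} we recall that vanishing is preserved by Galois
conjugation. We also show that the largest abelian subfield of the
Hecke field of $f$ has conductor $O(l^{12})$
(Proposition~\ref{conductor}). As a result, one vanishing twist usually
forces many twists of the same $f$ to vanish.

In \S\ref{means} we set up mean value estimates over $\NNN$. We use
them in \S\ref{simultaneous} to prove the central estimate
(Theorem~\ref{key}): up to logarithms, $n$ prescribed twists vanish
together with probability at most $1/n$. The obstacle here is the root
number, since no suitable cancellation is known among the Gauss sums of
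characters of small order. We get around it by multiplying the
mollified $L$-value by the complex conjugate of a sum over primes. This
spreads the dual side of the functional equation evenly over the
residue classes, after which Parseval's identity is enough. In
\S\ref{twists} we treat large conductors and prove Theorem~\ref{main}.

Averaging over Galois conjugates goes back to Rohrlich \cite{Rohrlich},
and Chinta \cite{Chinta} combined it with a mollifier. Our
Proposition~\ref{large} follows their method. For a fixed elliptic curve
and conductor $p$, Chinta obtained nonvanishing for orders above
$p^{7/8+\varepsilon}$. The exponent has been lowered to $45/52$
\cite{DK} and then to $7/10$ \cite{SSS}. For fixed $f$ and large $p$,
Pa\c sol and \c Turca\c s \cite{PT} treat all characters of conductor
$p^n$ with $n\ge4$. These results reach neither the characters of small
order nor the first two layers of the $\ZZ_p$-extension. In families of
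large prime level, mollified moments give fixed positive proportions of
nonvanishing. See \cite{IS,KM} for $\Gamma_0(l)$, \cite{Bui} for its
twists, and \cite{Zhou} for $\Gamma_1(l)$ in higher weight. At level
one, complete nonvanishing in weights divisible by four was recently
proved by $2$-adic methods \cite{Jin}. Our sum over primes resembles an
amplifier, although it serves a different purpose.

\subsection{}
Throughout, $l$ exceeds a suitable absolute constant. The letters $p$
and $\varpi$ denote primes, and $\tau$ is the divisor function. Put
\[
\Lambda=(\log l)\prod_{\varpi\mid l}(1+\varpi^{-1/2}).
\]
Then $\Lambda\le2\log l$ for prime $l$, and $\Lambda=l^{o(1)}$ in
general. We write $U\preccurlyeq V$ if $|U|\le C\Lambda^{C}V$ for an
absolute constant $C$. Other implied constants are absolute, except
that they may depend on an exponent $\varepsilon$ or $B$ when one
appears.

\section{Toric forms and Hecke fields}\label{galois}

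\subsection{}
For $N>1$, let $\zeta=\ee^{2\pi\ii/N}$ and consider the weight one
Eisenstein series
\[
s_{a/N}=\frac{\zeta^a+1}{2(\zeta^a-1)}
-\sum_{d\ge1}q^d\sum_{k\mid d}(\zeta^{ka}-\zeta^{-ka}),\qquad 0<a<N.
\]
A cusp form of weight two and level $N$ is \emph{toric} if it lies in
the span of the products $s_{a/N}s_{b/N}$. By the main theorem of
\cite{BG}, a newform $h$ of level $N$ is toric if and only if
$L(h,1)\ne0$.

If $f\in\NNN$ and $\psi$ has conductor $r$ prime to $l$, then
$f\otimes\psi$ is a newform of level $lr^2$. Every automorphism
$\sigma$ of $\CC$ permutes the series $s_{a/lr^2}$. This gives the
following case of a theorem of Shimura \cite{Shimura}, which holds for
all $\psi$:
\begin{equation}\label{shimura}
L(f,\psi,1)=0\quad\Longleftrightarrow\quad L(f^\sigma,\psi^\sigma,1)=0.
\end{equation}
We want to move $\psi$ while keeping $f$ fixed, so we need to control
the field $K_f=\QQ(a_f(n):n\ge1)$.

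\begin{proposition}\label{conductor}
The conductor $c_f$ of the largest abelian subfield of $K_f$ satisfies
$c_f\le16\,l^{12}$. Suppose that $\psi$ has order $m$ and
$L(f,\psi,1)=0$. Then $L(f,\psi^a,1)=0$ for all $a\in(\ZZ/m\ZZ)^*$ with
$a\equiv1\bmod (m,c_f)$.
\end{proposition}

\begin{proof}
Let $n=[K_f:\QQ]$. The $n$ conjugates of $f$ are linearly independent.
By the valence formula, a nonzero weight two form on $\Gamma_1(l)$
vanishes at infinity to order at most $l^2$. Hence $n\le l^2$, and the
matrix $(a_f(k)^\sigma)$, $k\le l^2$, has a nonzero minor of size $n$.
The square of this minor is an integer multiple of the discriminant of
$K_f$. The entries are at most $\tau(k)\sqrt k\le2l^2$ in absolute
value. By Hadamard's inequality, the root discriminant of $K_f$ is at
most $n(2l^2)^2\le4l^6$. The same bound then holds for its largest
abelian subfield $F$.

Let $\varpi^k$ exactly divide $c_f$, with $k\ge1$. The characters of
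$F$ whose conductor is not divisible by $\varpi^k$ form a proper
subgroup. So by the conductor-discriminant formula, the root
discriminant of $F$ is at least $c_f^{1/2}$. This proves the first
statement.

We have $K_f\cap\QQ(\mu_m)\subset\QQ(\mu_{(m,c_f)})$. Therefore, for $a$
as in the statement, there is a $\sigma$ that fixes $K_f$ and raises
$\mu_m$ to the power $a$. Now apply \eqref{shimura}.
\end{proof}

\section{Mean values}\label{means}

\subsection{}
Put $\lambda_f(n)=a_f(n)/\sqrt n$. We use the following standard facts
\cite[Chapters 5 and 14]{IK}. We have $|\lambda_f(n)|\le\tau(n)$, and
$|\lambda_f(\varpi)|\le1$ if $\varpi\mid l$. If $(n,l)=1$, then
$\overline{\lambda_f(n)}=\bar\chi(n)\lambda_f(n)$. For all $a$ and $k$,
\begin{equation}\label{hecke}
\lambda_f(a)\lambda_f(k)=\sum_{d\mid(a,k)}\chi(d)\lambda_f(ak/d^2).
\end{equation}
Finally, the Rankin--Selberg method and the bound
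$|\lambda_f|\le\tau$ give
\[
\langle f,f\rangle=\int_{\Gamma_0(l)\backslash\mathfrak H}|f|^2\,dx\,dy
\ll l(\log l)^{O(1)}.
\]
For a function $Z\colon\NNN\to\CC$, put
$\|Z\|^2=l^{-1}\sum_{f\in\NNN}|Z(f)|^2$. The next lemma is a well-known
form of the large sieve.

\begin{lemma}\label{sieve}
For any complex numbers $\alpha_b$,
\[
\Bigl\|\sum_{b\le l^{10}}\alpha_b\lambda_f(b)\Bigr\|^2
\preccurlyeq\sum_b\Bigl(1+\frac bl\Bigr)|\alpha_b|^2.
\]
In particular $\#\NNN\preccurlyeq l$.
\end{lemma}

\begin{proof}
Let $h=\sum_fz_ff$ with $z_f\in\CC$. The strip $0\le x<1$, $y>1/T$
covers $\Gamma_0(l)\backslash\mathfrak H$ with multiplicity $O(1+T/l)$
\cite[Lemma 2.10]{Iwaniec}. Integrate $|h|^2$ over this strip. Since
distinct newforms are orthogonal, we get
\[
\sum_{b\le T}\Bigl|\sum_fz_f\lambda_f(b)\Bigr|^2
\ll\Bigl(1+\frac Tl\Bigr)\langle h,h\rangle
\preccurlyeq(l+T)\sum_f|z_f|^2.
\]
The lemma follows by duality and a dyadic decomposition in $b$.
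\end{proof}

\subsection{}
Let $\mu_f$ be the Dirichlet inverse of $\lambda_f$. Thus
$\mu_f(kj^2)=\mu(k)\chi(j)\lambda_f(k)$ if $kj$ is squarefree, and
$\mu_f$ vanishes on integers that are not of this form. In particular
$|\mu_f|\le\tau$.

\begin{lemma}\label{bilinear}
Let $\beta(a,k)$ be complex numbers, independent of $f$ and supported
on $ak\le l^{10}$. Put
\[
Q_e(\beta)=\sum_{d,j,a,k\ge1}\Bigl(1+\frac{ak}l\Bigr)
\frac{\tau(ak)\,|\beta(da,edkj^2)|^2}{djak}.
\]
Then
\[
\Bigl\|\sum_{a,k}\beta(a,k)\frac{\lambda_f(a)\mu_f(k)}{\sqrt{ak}}\Bigr\|^2
\preccurlyeq Q_1(\beta),\qquad
\Bigl\|\sum_{a,k}\beta(a,k)
\frac{\overline{\lambda_f(a)}\mu_f(k)}{\sqrt{ak}}\Bigr\|^2
\preccurlyeq\max_{e\mid l}Q_e(\beta).
\]
\end{lemma}

\begin{proof}
By \eqref{hecke}, the first sum equals
\[
\sum_{d,j}\frac1{dj}\sum_{a,k}\theta(d,j,k)\,\beta(da,dkj^2)
\frac{\lambda_f(ak)}{\sqrt{ak}},
\]
where $\theta$ is independent of $f$ and $|\theta|\le1$. Apply Cauchy's
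inequality to the outer sum, whose weights add up to $O(\log^2l)$. Then
apply Lemma~\ref{sieve} to the inner sum, noting that $b=ak$ has
$\tau(b)$ factorizations.

In the second sum write $k=ek'$, where $(k',l)=1$ and every prime factor
of $e$ divides $l$. Only squarefree $e$ contribute, and for these
$|\mu_f(e)|\le1$. Moreover $\mu_f(k')=\chi(k')\overline{\mu_f(k')}$. So
the part with a given $e$ is $\mu_f(e)e^{-1/2}$ times the complex
conjugate of a sum of the first kind, with coefficients bounded by
$|\beta(a,ek')|$. Since $\sum_e e^{-1/2}\le\Lambda$, the triangle
inequality finishes the proof.
\end{proof}

\subsection{}
Let $\psi$ be primitive of conductor $r$ prime to $l$, with Gauss sum
$G(\psi)$. The root number of $f\otimes\psi$ is $\eta_f\omega(\psi)$,
where $\eta_f$ is the root number of $f$ and
\[
\omega(\psi)=\chi(r)\psi(l)G(\psi)^2/r
\]
\cite[Proposition 14.20]{IK}. Both factors have absolute value one, and
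the second does not depend on $f\in\NNN$. Put
\[
S_X=\sum_{a\ge1}\frac{\lambda_f(a)\psi(a)}{\sqrt a}V\Bigl(\frac aX\Bigr),
\qquad
M=\sum_{k\le K}\frac{\mu_f(k)\psi(k)}{\sqrt k},
\]
where $V(x)=\ee^{-x}$ and $K$ will be chosen later. Splitting the Mellin
integral of $f\otimes\psi$ gives
\begin{equation}\label{afe}
L(f,\psi,1)=S_X+\eta_f\,\omega(\psi)\,\overline{S_Y},
\qquad XY=\frac{lr^2}{4\pi^2}.
\end{equation}
When $r\le l^3$ we always take $X=Y=r\sqrt l/2\pi$, and we redefine
$V(x)$ to be zero for $x>\log^2l$. This introduces an error
$O(l^{-10})$ in \eqref{afe}.

\subsection{}
Let $\Psi$ be a nonempty set of primitive characters modulo $r$, and
let $\EE$ denote the average over $\psi\in\Psi$. For
$u\in(\ZZ/r\ZZ)^*$ put
\[
w(u)=\EE\,\psi(u),\qquad g(u)=\EE\,\omega(\psi)\psi(u).
\]
Quotients in the arguments of $w$ and $g$ are taken modulo $r$. Terms in
which some variable is not prime to $r$ are understood to be zero.

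\begin{lemma}\label{direct}
Suppose that $r\le l^3$ and $1\le K\le X'\le l^4$. Then
\[
\|\EE(S_{X'}M)-1\|^2\preccurlyeq\frac{K^3}{X'^2}
+\sum_{b,t}\Bigl(1+\frac bl\Bigr)\frac{\tau(b)^2\tau(t)\,|w(bt^2)|^2}{bt},
\]
where the sum is over $t\le K$ and $b\le KX'\log^2l$ with $bt^2>K$.
\end{lemma}

\begin{proof}
Expand the product. In the terms with $ak\le K$ we have
$V(a/X')=1+O(K/X')$. Since $\mu_f$ is inverse to $\lambda_f$, these
terms add up to $1$ with an error $\preccurlyeq K^{3/2}/X'$. To the
other terms apply Lemma~\ref{bilinear}, with $\beta(a,k)=w(ak)V(a/X')$
for $k\le K<ak$. Then put $b=ak$ and $t=dj$ in $Q_1(\beta)$.
\end{proof}

\section{Simultaneous vanishing}\label{simultaneous}

\subsection{}
We now bound the probability that several twists vanish together.
Nothing is assumed about the order of the characters, or about the
small integers in their kernels.

\begin{theorem}\label{key}
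Let $r\le l^{1/20}$ be prime to $l$. Let $\Psi$ be a nonempty set of
primitive characters modulo $r$ that is contained in a cyclic group of
characters. Then
\[
\#\{f\in\NNN: L(f,\psi,1)=0\text{ for all }\psi\in\Psi\}
\preccurlyeq\frac l{|\Psi|}.
\]
\end{theorem}

All the information we need about $w$ and $g$ is contained in the
following lemma.

\begin{lemma}\label{parseval}
Let $\Psi$ be as in the theorem. Let $h$ be $w$ or $g$, let $u$ be a
unit modulo $r$, and let $i\in\{\pm1,\pm2\}$. Then
\[
\sum_{r^{4/3}<n\le l}\frac{\tau(n)^2|h(un^i)|^2}{n}
\preccurlyeq\frac1{|\Psi|}.
\]
\end{lemma}

\begin{proof}
The map $\psi\mapsto\psi^i$ is at most two-to-one on $\Psi$. By
orthogonality of characters,
\[
\frac1{\varphi(r)}\sum_{v\in(\ZZ/r\ZZ)^*}|h(uv^i)|^2\le\frac2{|\Psi|}.
\]
For $x\ge r^{4/3}$ and $(v,r)=1$, Shiu's theorem \cite{Shiu} gives
\[
\sum_{\substack{x<n\le2x\\ n\equiv v\bmod r}}\tau(n)^2
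\ll\frac{x(\log2x)^3}{\varphi(r)}.
\]
Combine the two bounds and sum over dyadic intervals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{key}]
Take $K=l^{1/5}$, so that $K\ge r^4$. In this proof $\varpi$ runs over
the primes in $(K,2K]$ that do not divide $l$. They are prime to $r$.
Put
\[
R=\sum_\varpi\frac{\lambda_f(\varpi)\psi(\varpi)}{\sqrt\varpi},
\qquad \kappa=\sum_\varpi\frac1\varpi\asymp\frac1{\log l}.
\]
We will show that
\begin{equation}\label{variance}
\bigl\|\EE\bigl(L(f,\psi,1)\,M\,\overline R\bigr)-\kappa\bigr\|^2
\preccurlyeq\frac1{|\Psi|}.
\end{equation}
This proves the theorem, because each form being counted contributes
$\kappa^2/l$ to the left side.

By \eqref{hecke} and the relation
$\overline{\lambda_f(\varpi)}=\bar\chi(\varpi)\lambda_f(\varpi)$,
\begin{align*}
\overline R\,S_X&=\sum_\varpi\frac{S_{X/\varpi}}\varpi
+\sum_{\varpi,n}\bar\chi(\varpi)\bar\psi(\varpi)\psi(n)
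\frac{\lambda_f(\varpi n)}{\sqrt{\varpi n}}V\Bigl(\frac nX\Bigr),\\
R\,S_X&=\sum_{\varpi,n}\psi(\varpi n)
\frac{\lambda_f(\varpi n)}{\sqrt{\varpi n}}V\Bigl(\frac nX\Bigr)
+\sum_\varpi\frac{\chi(\varpi)\psi(\varpi)^2}\varpi S_{X/\varpi}.
\end{align*}
Multiply \eqref{afe} by $M\overline R$ and average over $\Psi$. We obtain
\begin{equation}\label{split}
\EE\bigl(L(f,\psi,1)M\overline R\bigr)
=\sum_\varpi\frac{\EE(S_{X/\varpi}M)}\varpi+Z_1+\eta_f(Z_2+Z_3)+O(l^{-5}).
\end{equation}
Here $Z_1$ is a sum of the first kind in Lemma~\ref{bilinear}, while
$Z_2$ and $Z_3$ are sums of the second kind. Their coefficients vanish
for $k>K$, and for $k\le K$ they are
\begin{align*}
\beta_1(a,k)&=\sum_{\varpi\mid a}\bar\chi(\varpi)\,
w\Bigl(\frac{ak}{\varpi^2}\Bigr)V\Bigl(\frac a{\varpi X}\Bigr),\\
\beta_2(a,k)&=\sum_{\varpi\mid a}
g\Bigl(\frac ka\Bigr)V\Bigl(\frac a{\varpi X}\Bigr),\\
\beta_3(a,k)&=\sum_\varpi\frac{\bar\chi(\varpi)}\varpi\,
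g\Bigl(\frac k{a\varpi^2}\Bigr)V\Bigl(\frac{a\varpi}X\Bigr).
\end{align*}
All three are supported on
\[
ak\le2K^2X\log^2l\le l^{19/20}\log^2l\le l.
\]
So the factors $1+ak/l$ and $1+b/l$ in Lemmas~\ref{bilinear} and
\ref{direct} are at most $2$. We treat the terms of \eqref{split} in
turn.

\emph{The main term.} Apply Lemma~\ref{direct} with $X'=X/\varpi$. Since
$X'\gg rl^{3/10}$, we have $K^3/X'^2\ll r^{-2}\le1/|\Psi|$. If
$bt^2>K\ge r^4$, then $b>r^{4/3}$ or $t>r^{4/3}$. In the first case we
sum over $b$ by Lemma~\ref{parseval} with $i=1$. In the second case we
sum over $t$ by the same lemma with $i=2$. The remaining variable
contributes a power of $\log l$. Therefore
\[
\Bigl\|\sum_\varpi\frac{\EE(S_{X/\varpi}M)}\varpi-\kappa\Bigr\|^2
\preccurlyeq\frac1{|\Psi|}.
\]

\emph{The terms $Z_1$ and $Z_2$.} An integer $a\le l$ has at most four
prime factors greater than $K$, so the sums defining $\beta_1$ and
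$\beta_2$ have at most four terms. In $Q_e(\beta_1)$ and $Q_e(\beta_2)$
only $d\le K$ occurs. Hence $\varpi\mid da$ forces $a=\varpi n$, and then
$\tau(ak)\le2\tau(nk)$. It follows that
\begin{align*}
Q_1(\beta_1)&\ll\sum_{d,j,n,k\le l}\frac{\tau(nk)}{djnk}
\sum_\varpi\frac1\varpi\Bigl|w\Bigl(\frac{d^2nkj^2}\varpi\Bigr)\Bigr|^2,\\
Q_e(\beta_2)&\ll\sum_{d,j,n,k\le l}\frac{\tau(nk)}{djnk}
\sum_\varpi\frac1\varpi\Bigl|g\Bigl(\frac{ekj^2}{n\varpi}\Bigr)\Bigr|^2.
\end{align*}
The inner sums are $\preccurlyeq1/|\Psi|$ by Lemma~\ref{parseval} with
$i=-1$, and the outer sums contribute a power of $\log l$. Thus
$\|Z_1\|^2$ and $\|Z_2\|^2$ are $\preccurlyeq1/|\Psi|$.

\emph{The term $Z_3$.} By Cauchy's inequality and Lemma~\ref{parseval}
with $i=-2$, we have $|\beta_3(a,k)|^2\preccurlyeq1/|\Psi|$ for all $a$
and $k$. Lemma~\ref{bilinear} now gives
$\|Z_3\|^2\preccurlyeq1/|\Psi|$.

Since $|\eta_f|=1$, these estimates prove \eqref{variance}.
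\end{proof}

\section{Twists of analytic rank zero}\label{twists}

\subsection{}
Theorem~\ref{key} covers the layers of a cyclotomic tower up to
conductor $l^{1/20}$. Beyond this point the Galois orbits are so large
that the sum $R$ is no longer needed.

\begin{proposition}\label{large}
Let $p\le l^{1/2000}$ be an odd prime not dividing $l$. There are
$O(l^{1-1/500})$ forms $f\in\NNN$ with $p\nmid c_f$ such that
$L(f,\psi,1)=0$ for some $\psi$ of conductor $p^n>l^{1/20}$.
\end{proposition}

\begin{proof}
Fix $r=p^n>l^{1/20}$, so that $n>100$, and fix a character $\psi_0$
modulo $p$. Let $\Psi$ consist of the characters $\psi_0\xi$, where $\xi$
is a character modulo $r$ of order exactly $p^{n-1}$. Every primitive
character modulo $r$ lies in one of these $p-1$ sets. If $p\nmid c_f$
and $L(f,\psi,1)=0$ for one $\psi\in\Psi$, then
Proposition~\ref{conductor} gives $\EE(L(f,\psi,1)M)=0$.

The function $w$ is bounded by $1$ and is supported on the subgroup
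$H=\{u:u^{p(p-1)}=1\}$, which has fewer than $p^2$ elements. We also have
$G(\psi)^2=\sum_v\psi(v)\mathrm{Kl}(1,v;r)$, where the Kloosterman sums
satisfy $|\mathrm{Kl}(1,v;r)|\le2\sqrt r$. Hence
\begin{equation}\label{kloosterman}
|g(u)|\le\frac1r\sum_v|\mathrm{Kl}(1,v;r)\,w(luv)|\le2p^2r^{-1/2}.
\end{equation}

Suppose first that $r>l^3$. In \eqref{afe} take $X=r^{3/2}$, so that
$Y\le r^{5/6}$, and let $K=r^{1/100}$. The terms of $\EE(S_XM)$ with
$ak\le K$ add up to $1+O(K^2/X)$. The other terms have $ak$ in at most
$p^2$ residue classes modulo $r$, and we bound them in absolute value.
We bound the dual sum by \eqref{kloosterman}. This gives
\[
\EE(L(f,\psi,1)M)=1+O\Bigl(r^\varepsilon p^2\Bigl(
\frac1{\sqrt K}+\frac{\sqrt{KX}}r+\frac{\sqrt{KY}}{\sqrt r}\Bigr)\Bigr).
\]
Since $p^2\le r^{1/3000}$, the error is $O(r^{-1/300})$. So no form is
counted in this range.

Now suppose that $l^{1/20}<r\le l^3$. Take $K=l^{1/100}$ and put
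$T=KX\log^2l$, where $X=r\sqrt l/2\pi$. We estimate the sum in
Lemma~\ref{direct} for $X'=X$, bounding all divisor functions and
logarithms by $l^\varepsilon$. There are three contributions.
\begin{enumerate}
\item For each $t$ there are $O(p^2T/r)$ values $b\le T$ with
$bt^2\in H$. So the term $b/l$ contributes
$O(l^\varepsilon p^2Kl^{-1/2})$.
\item In what remains, consider the terms with $bt^2<r$. Here $bt^2$
takes at most $p^2$ values, and $bt>K^{1/2}$. They contribute
$O(l^\varepsilon p^2K^{-1/2})$.
\item If $bt^2\ge r$, then $b\ge r/K^2$, and for each $t$ the variable
$b$ lies in at most $p^2$ classes modulo $r$. These terms contribute
$O(l^\varepsilon p^2K^2/r)$.
\end{enumerate}
Therefore $\|\EE(S_XM)-1\|^2\ll l^\varepsilon p^2K^{-1/2}$. By
Lemma~\ref{bilinear} and \eqref{kloosterman},
\[
\|\EE(\omega(\psi)\overline{S_X}M)\|^2
\ll l^\varepsilon\frac{p^4}r\Bigl(1+\frac Tl\Bigr)
\ll l^\varepsilon p^4K^{-1/2}.
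\]
So $\EE(L(f,\psi,1)M)$ vanishes for $O(p^4l^{1-1/200+\varepsilon})$ forms
$f$. There are $O(p\log l)$ choices of $n$ and $\psi_0$ in this range,
and $p^5\le l^{1/400}$. The proposition follows.
\end{proof}

\subsection{}
We can now assemble the main theorem. As usual, $\pi(P)$ is the number
of primes up to $P$.

\begin{theorem}\label{main}
There is an absolute constant $A$ such that the following statements
hold for every large $l$ and every $\chi$.
\begin{enumerate}
\item There are $O(l\Lambda^A)$ pairs $(f,p)$, with $f\in\NNN$ and
$p\le l^{1/2000}$, such that $L(f,\psi,1)=0$ for some nontrivial
finite order character $\psi$ of the cyclotomic $\ZZ_p$-extension of
$\QQ$.
\item Let $\Lambda^A\le D\le P\le l^{1/2000}$. The number of pairs
$(f,p)$, with $f\in\NNN$ and $p\le P$, such that $L(f,\psi,1)=0$ for some
$\psi$ of $p$-power conductor and order greater than $D$ is
\[
\ll\pi(P)\Bigl(\#\NNN\,\frac{\log\log l}{\log D}+\frac l{D^{1/4}}\Bigr).
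\]
\end{enumerate}
\end{theorem}

\begin{proof}
We take $A\ge3$. By Proposition~\ref{conductor}, for each $f$ there are
$O(\log l)$ primes dividing $2lc_f$. These pairs fit within both bounds,
and so do the pairs counted in Proposition~\ref{large}. We may therefore
assume that $p\nmid2lc_f$ and that $\psi$ has conductor at most
$l^{1/20}$. The characters of $p$-power conductor and a given order
$m>1$ are the generators of a single cyclic group, and they all have the
same conductor.

(1) Here $\psi$ has order $p^k$ with $k\ge1$. Since $p\nmid c_f$,
Proposition~\ref{conductor} shows that all $\varphi(p^k)$ twists of this
order vanish. By Theorem~\ref{key}, the number of pairs is
\[
\preccurlyeq\sum_{p\le l}\sum_{k\ge1}\frac l{\varphi(p^k)}\preccurlyeq l.
\]

(2) We first discard the pairs with $(p-1,c_f)>D^{1/4}$. For fixed $f$,
\begin{align*}
\sum_{p\le P}\log\,(p-1,c_f)
&=\sum_{\varpi^k\mid c_f}\log\varpi\cdot
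\#\{p\le P:p\equiv1\bmod\varpi^k\}\\
&\ll\pi(P)\sum_{\varpi\mid c_f}\frac{\log\varpi}\varpi+\sqrt P\log c_f
\ll\pi(P)\log\log l.
\end{align*}
Here we used the Brun--Titchmarsh inequality for $\varpi^k\le\sqrt P$
and the trivial bound otherwise. In the last step we used
$c_f\le16\,l^{12}$ and $P\ge\log^3l$. So for each $f$ we discard
$O(\pi(P)\log\log l/\log D)$ primes.

Consider a remaining pair, with a vanishing twist of order $m>D$. Since
$m$ divides $(p-1)p^k$ for some $k$, the integer $e=(m,c_f)$ satisfies
$e\le D^{1/4}\le m^{1/4}$. The characters of order $m$ fall into
$\varphi(e)$ orbits under the exponents $a\equiv1\bmod e$, and each orbit
has $\varphi(m)/\varphi(e)$ elements. By Proposition~\ref{conductor},
the twists of $f$ vanish on an entire orbit. Given $p$ and $m$,
Theorem~\ref{key} therefore bounds the number of such $f$ by
\[
\preccurlyeq l\sum_{e\mid m,\ e\le m^{1/4}}\frac{\varphi(e)^2}{\varphi(m)}
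\ll lm^{-2/5}.
\]

It remains to sum over $p$ and $m$. A given $m$ divides $p-1$ for at
most $P/m$ primes $p\le P$, so the orders dividing $p-1$ contribute
$\preccurlyeq lPD^{-2/5}$. The other orders are $m=m_0p^k$ with
$m_0\mid p-1$ and $k\ge1$. For these $m^{-2/5}\le D^{-1/3}p^{-k/15}$, so
they contribute
\[
\preccurlyeq lD^{-1/3}\sum_{p\le P}\tau(p-1)p^{-1/15}\ll lPD^{-1/3}.
\]
If $A$ is large enough, then $D^{1/12}$ absorbs $\log P$ and the hidden
power of $\Lambda$. The total is then $O(\pi(P)\,lD^{-1/4})$.
\end{proof}

\begin{remark}
There are $\gg l/\log\log l$ newforms of weight two on $\Gamma_0(l)$,
and $\gg l^2$ on $\Gamma_1(l)$ \cite{Martin}. So in either family the
\emph{proportion} of exceptional pairs in part (2) is
$O(\log\log l/\log D)$. For $D=\Lambda^C$ this is $O(1/C)$.
\end{remark}

\begin{corollary}
If $(f,p)$ is not one of the exceptional pairs in part \textup{(1)}, then
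the rank of $A_f$ over every layer of the cyclotomic $\ZZ_p$-extension
equals its rank over $\QQ$. If it is not one of the exceptional pairs in
part \textup{(2)}, then $A_f(\QQ(\mu_{p^\infty}))\otimes\QQ$ is spanned
by points defined over cyclic fields of degree at most $D$.
\end{corollary}

\begin{proof}
Let $F/\QQ$ be finite abelian, and let $\psi$ be a character of its
Galois group. Kato proved that the $\psi$-part of $A_f(F)$ is finite if
$\prod_\sigma L(f^\sigma,\psi,1)\ne0$ \cite[Corollary 14.3]{Kato}. By
\eqref{shimura}, this product vanishes only if $L(f,\psi',1)=0$ for some
$\psi'$ with the same order and conductor as $\psi$. So only the trivial
character occurs in $A_f(F)\otimes\CC$ in the first case, and only
characters of order at most $D$ occur in the second.
\end{proof}

\begin{corollary}
Let $B>0$. For every large $l$ there is a prime $p\le\Lambda^{A+B+2}$,
not dividing $2l$, with the following property. If $\psi$ has order $p$
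and conductor $p^2$, then $f\otimes\psi$ is toric of level $lp^4$ for all
but $O(l\Lambda^{-B})$ newforms $f$ on $\Gamma_0(l)$, and for all but
$O(l^2\Lambda^{-B})$ newforms $f$ on $\Gamma_1(l)$.
\end{corollary}

\begin{proof}
Let $E_0(p)$ and $E_1(p)$ count the forms in the two families that have
a vanishing twist of order $p$ and conductor $p^2$. Part (1) of
Theorem~\ref{main}, applied to each $\chi$, gives
\[
\sum_{p\le l^{1/2000}}\Bigl(\frac{E_0(p)}l+\frac{E_1(p)}{l^2}\Bigr)
\ll\Lambda^A.
\]
For large $l$ we have $\Lambda^{A+B+2}\le l^{1/2000}$, and at least
$\Lambda^{A+B}$ primes below $\Lambda^{A+B+2}$ do not divide $2l$. For
one of them the summand is $O(\Lambda^{-B})$. The remaining twists have
analytic rank zero, so they are toric by \cite{BG}.
\end{proof}

\begin{remark}
The exponents $1/20$ and $1/2000$ have not been optimized. The need to
exclude characters of small order is more serious. For trivial $\chi$
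and $\psi$, the sign of the functional equation forces about half of the
values to vanish when $l$ is prime. In general $K_f$ contains the values
of $\chi$, so a character whose order divides that of $\chi$ has no other
conjugates over $K_f$, and our method says nothing about it. In
particular, we do not decide whether almost all newforms on $\Gamma_1(l)$
are themselves toric.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BG} L.~A. Borisov and P.~E. Gunnells, \emph{Toric modular forms
and nonvanishing of $L$-functions}, J. Reine Angew. Math. \textbf{539}
(2001), 149--165.

\bibitem{Bui} H.~M. Bui, \emph{Twists of automorphic $L$-functions at the
central point}, arXiv:1302.6021.

\bibitem{Chinta} G.~Chinta, \emph{Analytic ranks of elliptic curves over
cyclotomic fields}, J. Reine Angew. Math. \textbf{544} (2002), 13--24.

\bibitem{Coates} J.~Coates, \emph{The enigmatic Tate--Shafarevich group},
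Fifth International Congress of Chinese Mathematicians, Amer. Math. Soc.,
2012, 43--50.

\bibitem{DK} A.~Dasgupta and R.~Khan, \emph{Upper bounds for analytic ranks
of elliptic curves over cyclotomic fields}, arXiv:2502.19566.

\bibitem{DFK} C.~David, J.~Fearnley and H.~Kisilevsky, \emph{Vanishing of
$L$-functions of elliptic curves over number fields}, arXiv:math/0406012.

\bibitem{Iwaniec} H.~Iwaniec, \emph{Spectral methods of automorphic forms},
2nd ed., Amer. Math. Soc., 2002.

\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory},
Amer. Math. Soc., 2004.

\bibitem{IS} H.~Iwaniec and P.~Sarnak, \emph{The non-vanishing of central
values of automorphic $L$-functions and Landau--Siegel zeros}, Israel J.
Math. \textbf{120} (2000), 155--177.

\bibitem{Jin} S.~Jin, \emph{Zagier's central period conjecture and
determination of eigenforms by fixed quadratic twists}, arXiv:2612.28377.

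\bibitem{Kato} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta
functions of modular forms}, Ast\'erisque \textbf{295} (2004), 117--290.

\bibitem{KM} E.~Kowalski and P.~Michel, \emph{The analytic rank of $J_0(q)$
and zeros of automorphic $L$-functions}, Duke Math. J. \textbf{100} (1999),
503--542.

\bibitem{Martin} G.~Martin, \emph{Dimensions of the spaces of cusp forms and
newforms on $\Gamma_0(N)$ and $\Gamma_1(N)$}, J. Number Theory \textbf{112}
(2005), 298--331.

\bibitem{MR} B.~Mazur and K.~Rubin, \emph{Arithmetic conjectures suggested by
the statistical behavior of modular symbols}, Exp. Math. \textbf{32} (2023),
657--672.

\bibitem{PT} V.~Pa\c sol and G.~C. \c Turca\c s, \emph{Central nonvanishing
of Dirichlet twists and stabilization in cyclotomic towers},
arXiv:2612.41574.

\bibitem{Rohrlich} D.~E. Rohrlich, \emph{On $L$-functions of elliptic curves
and cyclotomic towers}, Invent. Math. \textbf{75} (1984), 409--423.

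\bibitem{SSS} Shekhar, Singh and Singh, \emph{Power-saving bounds for
analytic and Mordell--Weil ranks of elliptic curves over cyclotomic fields},
arXiv:2612.16888.

\bibitem{Shimura} G.~Shimura, \emph{On the periods of modular forms}, Math.
Ann. \textbf{229} (1977), 211--221.

\bibitem{Shiu} P.~Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative
functions}, J. Reine Angew. Math. \textbf{313} (1980), 161--170.

\bibitem{Zhou} Z.~Zhou, \emph{Nonvanishing of the family of
$\Gamma_1(q)$-automorphic $L$-functions at $s=1/2$}, arXiv:2612.47831.

\end{thebibliography}

\end{document}
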